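\documentclass[twoside]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{rmk}[Thm]{Remark}
\newenvironment{Rmk}{\begin{rmk}\em}{\end{rmk}}
\newtheorem{exm}[Thm]{Example}
\newenvironment{Exm}{\begin{exm}\em}{\end{exm}}
\newenvironment{Prf}[1][Proof]{\par\medskip\noindent{\bf #1.} }{\par\noindent{\bf QED}\par\medskip}
\newcommand{\OM}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sm}{\setminus}
\newcommand{\spn}{\mathit{satur}\,}

\title{Equidecomposability by Sets, Invariant Measures,\\ and Amenable Actions in Finite Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Synopsis}

Levy \cite[\S3.3]{Le} proved that, for a discrete group acting on a locally compact space, the invariant Radon measures decide when one semi-continuous function can be cut up and moved under another. His pieces are real-valued functions. For a set $E$ this gives a decomposition into sets only of some multiple $pE$, and he asked whether $p$ can be prescribed.

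We prove that {\em the pieces can be taken to be sets} whenever the action is amenable, the space is finite-dimensional, and the inequality between the integrals is strict (Theorem~\ref{Thm:Main}). Every action of an amenable group is amenable. The action need not be minimal or free, the space need not be compact, and the measures may be infinite. In algebraic terms, the type semigroup of every such action is almost unperforated. For totally disconnected spaces we also obtain a version with sets of Levy's theorem on exact countable equidecomposition (Theorem~\ref{Thm:Eq}).

The closest results are recent. Glasner and Liu \cite{GL} proved comparison by probability measures for countable amenable groups acting on compact zero-dimensional spaces, which answers Levy's question for these groups. They proved almost unperforation for minimal Cantor actions and left the non-minimal case undecided. Elek and Tim\'ar \cite{ET} and Liu, Ma and Wu \cite{LMW} extended the minimal case to amenable ample groupoids. Without minimality, \cite{LMW} obtains almost unperforation under a supramenability assumption, which excludes groups containing a free subsemigroup of rank two.

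The present work goes further in two directions.
\begin{itemize}
\item Minimality is removed, for amenable actions and for amenable ample groupoids. This settles the question left in \cite{GL}.
\item Dimension zero is replaced by any finite dimension, with no freeness assumption. In particular, every minimal amenable action of a countable group on a finite-dimensional compact metrizable space has dynamical comparison. This is the finite-dimensional case of \cite[Conjecture D]{GGKN} and \cite[Problem XXXIII]{STW}. The zero-dimensional case is in \cite{LMW}.
\end{itemize}

Section~\ref{S:ST} contains the statements and Section~\ref{S:PF} the proofs. There are two main new steps. The first holds for every group and in every dimension: a very weak cancellation property already implies almost unperforation. The second divides the target of a decomposition into $d+1$ large parts, one for each of $d+1$ invariant zero-dimensional sets covering the space. Section~\ref{S:AP} gives applications. We do not settle the problem for infinite-dimensional spaces.

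\section*{Notations}

A discrete group $G$, with unit $e$, acts by homeomorphisms on a locally compact Hausdorff space $\OM$. Group elements are denoted by $x$ and points by $\om$, and $(xf)(\om)=f(x^{-1}\om)$. For $E\subset\OM$ we write $1_E$ for its characteristic function, $\overline E$ for its closure, $E^\circ$ for its interior, and $\spn E=\bigcup_x xE$. We put $\bZ^+=\{0,1,2,\dots\}$. The continuous real functions with compact support form the space $C_{00}$, with positive cone $C_{00}^+$. The abbreviations u.s.c.\ and l.s.c.\ stand for upper and lower semi-continuous.

The action is {\bf amenable} if for every compact $K\subset\OM$, finite $S\subset G$ and $\varepsilon>0$ there is a continuous map $\om\mapsto\rho_\om$ from $\OM$ to the probability vectors in $\ell^1(G)$ with
$$\|x\rho_\om-\rho_{x\om}\|_1<\varepsilon\qquad(\om\in K,\ x\in S).$$
If $G$ is amenable, a constant map will do.

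\section{Equidecomposability by Sets and the Invariant Measures}\label{S:ST}

\subsection{Introduction}

Cutting a function into translates of sets preserves all invariant integrals. The converse has two stages. Convex separation turns a strict inequality between integrals into a decomposition of $n+1$ copies of one function inside $n$ copies of the other. The copies must then be removed. The first stage is essentially in \cite{Le}. The second is our subject.

\begin{Rmk}
Other earlier results on the second stage concern groups of subexponential growth in dimension zero \cite{DZ}, minimal actions of groups of polynomial growth in any dimension \cite{Na}, and minimal amenable actions of certain non-amenable groups in any dimension \cite{GGKN}. For {\em free} actions of amenable groups, finite dimension reduces to dimension zero by \cite{KS}; see \cite{GL}. The relation used below is Kerr's subequivalence \cite{Ke}, extended to multiples as in Ma's generalized type semigroup \cite{Ma}.
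\end{Rmk}

\subsection{Upper and Lower Functions}\label{SS:UL}

An {\bf upper function} is a u.s.c.\ function $\OM\to\bZ^+$ with compact support, that is, a finite sum of characteristic functions of compact sets. A {\bf lower function} is an l.s.c.\ function $\OM\to\bZ^+\cup\{\I\}$.

\providecommand{\I}{\infty}

\begin{Def}
For arbitrary $f,g:\OM\to\bZ^+\cup\{\infty\}$ write $f\prec g$ if there are finitely many compact sets $K_i$ (the {\bf pieces}) and elements $x_i\in G$ with
$$f\le\sum_i1_{K_i},\qquad\sum_i1_{x_iK_i}\le g.$$
\end{Def}

Such relations can be added. We shall use the following facts constantly.

\begin{Lem}\label{Lem:Calc}
Let $b,b_j,s,t$ be lower functions and let $K_i$ be finitely many compact sets.
\begin{enumerate}
\item {\em (Thickening.)} If $\sum1_{K_i}\le b$, the same holds for suitable compact neighbourhoods of the $K_i$. This is also true with $\prec$ in place of $\le$.
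\item {\em (Refinement.)} If $\sum_i1_{K_i}\le\sum_j1_{V_j}$ for finitely many open $V_j$, there are compact $K_{ij}\subset K_i\cap V_j$ with $K_i=\bigcup_jK_{ij}$, pairwise disjoint for each fixed $j$.
\item {\em (Splitting.)} If $a$ is upper and $a\le b_1+\dots+b_n$, then $a\le a_1+\dots+a_n$ with upper $a_j\le b_j$. In particular, open pieces may be used to prove $a\prec b$.
\item {\em (Transitivity.)} If $f\prec g$ and $g\prec b$, then $f\prec b$.
\item {\em (Substitution.)} If $f\prec s+t$, $s\prec g$ and $g+t\le b$, then $f\prec b$.
\end{enumerate}
\end{Lem}

\begin{Prf}
1. The inequality says that each $\bigcap_{i\in I}K_i$ misses the closed set $\{b<\#I\}$. By compactness these finitely many conditions persist for small compact neighbourhoods. For $\prec$, first thicken the pieces, then apply the first assertion to the sum of the characteristic functions of their interiors.

2. Induct on the number of pairs with $K_i\cap V_j\ne\emptyset$. If there is none, all $K_i$ are empty. Otherwise, say $K_1\cap V_1\neq\emptyset$. Replace $K_1$ by $K_1\sm V_1$ and $V_1$ by $V_1\sm K_1$. Both sides of the inequality drop by $1_{K_1\cap V_1}$, so induction gives sets $K_{ij}$, with $K_{11}=\emptyset$. For $j\ge2$ enlarge $K_{1j}$ to a compact neighbourhood relative to $K_1$, still inside $V_j$ and disjoint from the other $K_{ij}$. The part of $K_1$ outside the relative interiors of these sets is a compact subset of $V_1$. Take it as $K_{11}$. It misses the other $K_{i1}$, since they miss $K_1$.

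3. Truncate the $b_j$ at $\max a$ and apply 2 to the level sets.

4. Let $(K_i,x_i)$ witness $f\prec g$. By 1 there are open $V_j$ and $y_j\in G$ with $g\le\sum1_{V_j}$ and $\sum1_{y_jV_j}\le b$. Apply 2 to the sets $x_iK_i$ and $V_j$, and move $x_i^{-1}K_{ij}$ by $y_jx_i$.

5. By 3, $f\prec a_1+a_2$ with upper $a_1\le s$, $a_2\le t$. Now $a_1+a_2\prec g+a_2\le b$, and 4 applies.
\end{Prf}

\begin{Rmk}\label{Rmk:Amp}
{\bf Passing from functions to sets.} Let $C_N$ be cyclic of order $N$, and let $G\times C_N$ act on $\OM\times C_N$. Denote by $\bar f$ the sum of $f$ over the $N$ sheets. For upper $a$ and lower $b$ on the product,
$$a\prec b\iff\bar a\prec\bar b.$$
One direction is summation. For the other, move $a$ to a single sheet, use $\bar a\prec\bar b$ there, and distribute the result among the sheets by splitting.

An upper (lower) function on $\OM$ bounded by $N$ is the sum over the sheets of a compact (open) set. In a relation $ka\prec Mb$ we may truncate $b$, since there are finitely many pieces. Amenability and the conditions (D) and (W) below pass to the product. So in proving an implication $ka\prec Mb\Rightarrow a\prec b$ we may assume that $a=1_A$ and $b=1_B$, with $A$ compact and $B$ open.
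\end{Rmk}

\subsection{Three Theorems}

Our dimension hypothesis is
\begin{itemize}
\item[(D)] Either $\OM$ is totally disconnected, or $G$ is countable and $\OM$ is second countable and of finite covering dimension.
\end{itemize}

\begin{Thm}\label{Thm:Main}
Suppose the action is amenable and {\em (D)} holds. Let $a$ be an upper function, $b$ a lower function, and $U=\spn\{b>0\}$.
\begin{itemize}
\item[(i)] If $(n+1)a\prec nb$ for some $n\ge1$, then $a\prec b$.
\item[(ii)] If $a$ vanishes outside $U$, and $\int a\,d\lambda<\int b\,d\lambda$ for every non-zero invariant Radon measure $\lambda$ on $U$, then $a\prec b$.
\end{itemize}
\end{Thm}

Conversely, $a\prec b$ forces $a$ to vanish outside $U$ and gives the inequalities in (ii) with $\le$.

Call a lower function $f$ {\bf soft} if $\spn\{f>a\}=\spn\{f>0\}$ for every upper $a\le f$. For example, in a minimal action on a compact space, $1_V$ is soft whenever $V$ is open and not closed.

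\begin{Thm}\label{Thm:Eq}
Suppose the action is amenable and $\OM$ is totally disconnected. Let $f,g$ be soft lower functions whose level sets $\{f\ge j\}$, $\{g\ge j\}$, $j\ge1$, are $\sigma$-compact. Suppose that $\{f>0\}$ and $\{g>0\}$ have the same saturation $U$, and that $f$ and $g$ have the same integral for every invariant Radon measure on $U$. Then there are compact open sets $E_1,E_2,\dots$ and $x_1,x_2,\ldots\in G$ with
$$f=\sum_n1_{E_n},\qquad g=\sum_n1_{x_nE_n}.$$
\end{Thm}

The third theorem needs neither amenability nor (D). Consider the condition
\begin{itemize}
\item[(W)] For every $M\ge1$ there is $k=k(M)$ such that $ka\prec Mb$ implies $a\prec b$, for all upper $a$ and lower $b$.
\end{itemize}

\begin{Thm}\label{Thm:Red}
Any action satisfying {\em (W)} has properties {\em (i)} and {\em (ii)} of Theorem~\ref{Thm:Main}.
\end{Thm}

Since (i) gives (W) with $k=M+1$, the two conditions are equivalent.

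\begin{Exm}
Strictness and softness cannot be omitted. Let $\bZ$ act on its one-point compactification, and let $f=1+1_{\{0\}}$, $g=1$. The only invariant probability measure sits at infinity, so $f$ and $g$ have the same integrals. If $f\prec g$, the pieces can be thickened to compact open sets, which are finite or cofinite. For large $N$ each piece and its translate have equally many points in $[-N,N]$, which gives $2N+2\le2N+1$. Thus $f\not\prec g$. The conclusion of Theorem~\ref{Thm:Eq} fails too, since by compactness a decomposition of $f$ into compact open sets is finite.
\end{Exm}

\begin{Rmk}
Amenability cannot be omitted either. Boldrini and Prasad \cite{BP} construct minimal Cantor actions of a free group without comparison.
\end{Rmk}

\section{Proofs}\label{S:PF}

\subsection{From Measures to Multiples}

The separation argument here is Levy's \cite[\S3.4]{Le}. We include it in the form we need.

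\begin{Lem}\label{Lem:HB}
For any action, the hypothesis of Theorem~\ref{Thm:Main}(ii) implies that $(n+1)a\prec nb$ for some $n\ge1$.
\end{Lem}

\begin{Prf}
We may assume $\OM=U$. For $f\in C_{00}$ let $p(f)$ be the infimum of all $\theta>0$ for which there are finitely many $f_i\in C_{00}^+$ and $x_i\in G$ with
$$f\le\sum x_if_i,\qquad\sum f_i\le\theta b.$$
A partition of unity shows that $p$ is finite. It is sublinear and vanishes on non-positive functions. Let $\Lambda$ be the set of invariant Radon measures dominated by $p$ on $C_{00}^+$. It is compact for pointwise convergence on $C_{00}$, and $\int b\,d\lambda\le1$ for $\lambda\in\Lambda$.

Given $f_0\in C_{00}^+$, Hahn--Banach gives a linear functional $\mu\le p$, necessarily positive, with $\mu(f_0)=p(f_0)$. For $f\in C_{00}^+$ put
$$\lambda(f)=\sup\Big\{\sum\mu(x_if_i):\ f=\textstyle\sum f_i,\ f_i\in C_{00}^+,\ x_i\in G\Big\}.$$
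The Riesz decomposition property shows that $p(\sum x_if_i)\le p(\sum f_i)$, and that $\lambda$ is additive. Hence $\lambda\in\Lambda$ and $\lambda(f_0)\ge p(f_0)$.

Suppose $p(f_0)\ge1$ for all $f_0\in C_{00}^+$ with $f_0\ge a$. The sets $\{\lambda\in\Lambda:\lambda(f_0)\ge1\}$ are then non-empty, compact and directed downwards. A common point satisfies $\int a\,d\lambda\ge1\ge\int b\,d\lambda$, contrary to the hypothesis.

So $a\le\sum_{i=1}^Ix_if_i$ and $\sum f_i\le\theta b$ with $0<\theta<1$. For an integer $N>I$, the upper functions $a_i=\lfloor Nf_i\rfloor$ satisfy $\sum x_ia_i\ge(N-I)a$ and $\sum a_i\le\lceil N\theta\rceil b$. For large $N$ we have $N-I>\lceil N\theta\rceil$.
\end{Prf}

\subsection{Removing the Multiples}

We prove Theorem~\ref{Thm:Red}. The plan is to match greedily until the unmatched remainder is very small, and then to undo part of the matching so that enough of the target is free to receive the remainder. Making a remainder small in this way is close to the non-minimal argument of \cite{GL}, and greedy matching in positive dimension is used in \cite{Na}. The undoing step is what deals with infinite measures and with paradoxical parts of the space.

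\begin{Lem}\label{Lem:Ray}
Let $E,C$ be compact and $W,Y$ open, with $W\subset Y\cup C$ and
$$1_E+n1_C\prec n1_W.$$
For every $h\ge1$, the set $E$ is a union of two compact sets $E',E''$ with
$$1_{E'}\prec n1_{Y\cap W},\qquad h1_{E''}\prec n1_W.$$
\end{Lem}

\begin{Prf}
By thickening and two applications of refinement, there are finitely many open sets $U_p$, elements $x_p$, and indices $\sigma(p)\in\{0,\dots,n\}$, $\tau(p)\in\{1,\dots,n\}$ with these properties. The $U_p$ with $\sigma(p)=0$ cover $E$. For each $j\ge1$, the $U_p$ with $\sigma(p)=j$ cover $C$, and the $x_pU_p$ with $\tau(p)=j$ are disjoint subsets of $W$.

Consider sequences $w=(p_1,\dots,p_l)$, $1\le l\le h$, with $\sigma(p_1)=0$ and $\sigma(p_{i+1})=\tau(p_i)$. Put $x_w=x_{p_l}\cdots x_{p_1}$, and let $U_w$ be the open set of $\om$ with $x_{p_{i-1}}\cdots x_{p_1}\om\in U_{p_i}$ for all $i\le l$. A point of $x_wU_w$, together with $\tau(p_l)$, determines $p_l$, then $p_{l-1}$, and so on until an index $\sigma=0$ is met. Thus it determines $w$, and
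$$\sum_w1_{x_wU_w}\le n1_W.$$
Let $O'=\bigcup_w(U_w\cap x_w^{-1}Y)$, and let $O''$ be the union of the $U_w$ with $l=h$. These open sets cover $E$. Indeed, a sequence that has not led into $Y$ has led into $C$, and can be continued. Choose compact $E'\subset O'$ and $E''\subset O''$ with union $E$. The first relation follows at once. The second follows because a point of $O''$ lies in $U_w$ for $h$ different sequences $w$.
\end{Prf}

Fix a compact $A$ and an open $B$. A {\bf state} is a pair $(R,Y)$ obtained from $(A,B)$ by finitely many {\bf steps}
$$(R,Y)\longmapsto(R^*,Y^*)=(R\sm x^{-1}Y,\ Y\sm xR),\qquad x\in G.$$
The set $R$ stays compact, $Y$ stays open, and both decrease. After a step with $x$, all later states satisfy $xR\cap Y=\emptyset$.

\begin{Lem}\label{Lem:State}
Let $(R,Y)$ be a state.
\begin{itemize}
\item[a.] If $K\subset B$ is compact, $t$ is lower and $j1_A\prec t$, then $j(1_R+1_{K\sm Y})\prec t$.
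\item[b.] If $V\supset R$ is open and $L\subset Y$ is compact, then $1_A\prec1_V+1_{B\sm L}$.
\end{itemize}
\end{Lem}

\begin{Prf}
Both statements are clear for $(A,B)$. We check that they survive a step.

For a., use transitivity and the pointwise inequality
$$1_{xR^*}+1_{K\sm Y^*}\le1_{xR}+1_{K\sm Y}.$$

For b., let $V\supset R^*$ and $L\subset Y^*$. The compact set $x(R\sm V)$ lies in $Y\cap xR$, hence in $Y\sm L$. Choose a relatively compact open $O\supset R\sm V$ with $x\overline O\subset Y\sm L$. Statement b.\ for $(R,Y)$ gives
$$1_A\prec1_V+1_O+1_{B\sm(L\cup x\overline O)}.$$
Now substitute, using $1_O\prec1_{x\overline O}$.
\end{Prf}

\begin{Prf}[Proof of Theorem~\ref{Thm:Red}]
By Lemma~\ref{Lem:HB} it suffices to prove (i). By Remark~\ref{Rmk:Amp} we may assume $(n+1)1_A\prec n1_B$. Choose an open $W$, with compact closure $K\subset B$, such that $(n+1)1_A\prec n1_W$. By Lemma~\ref{Lem:State}a, every state satisfies
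\begin{equation}\label{eq:state}
(n+1)(1_R+1_{K\sm Y})\prec n1_W.
\end{equation}
So Lemma~\ref{Lem:Ray} applies to every state, with $C=K\sm Y$ and with either $E=R$ or $E=C$. With $k(\cdot)$ as in (W), put
$$T=k\big((2n+1)(n+1)\big),\qquad h=T\,k(Tn).$$

{\em Making the remainder small.} Start from $(R_0,Y_0)=(A,B)$. Given $(R_t,Y_t)$, write $R_t=E_t\cup D_t$ with compact sets satisfying
$$1_{E_t}\prec n1_{Y_t\cap W},\qquad h1_{D_t}\prec n1_W.$$
Perform one step for each group element used in the first relation, and call the result $(R_{t+1},Y_{t+1})$. Stop at $(R,Y)=(R_T,Y_T)$. Then $R\subset E\cup D$, where
$$E=R\cap\bigcap_{t<T}E_t,\qquad D=\bigcup_{t<T}D_t.$$
The group elements used for $E_t$ move $E$ outside $Y_{t+1}$. Intersecting the pieces with $E$, we get $1_E\prec n1_{W\cap(Y_t\sm Y_{t+1})}$. These targets are disjoint for different $t$, so $T1_E\prec n1_W$. Also $h1_D\prec Tn1_W$, and (W) gives $T1_D\prec1_W$. Therefore
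\begin{equation}\label{eq:small}
T1_R\prec(n+1)1_W.
\end{equation}

{\em Freeing part of the target.} Apply Lemma~\ref{Lem:Ray} to $C=K\sm Y$ itself, with $T$ in place of $h$. This gives $C=C'\cup C''$ with $1_{C'}\prec n1_Y$ and $T1_{C''}\prec n1_W$. By thickening, there is a relatively compact open $O$ with $C''\subset O\subset B$ and
\begin{equation}\label{eq:deep}
T1_{\overline O}\prec n1_W.
\end{equation}
Some open neighbourhood $V'$ of $C'$ still satisfies $1_{V'}\prec n1_Y$, and $K\sm V'$ is a compact subset of $Y\cup O$. Hence
\begin{equation}\label{eq:full}
1_K\prec(n+1)1_{Y\cup O}.
\end{equation}
Since $W\subset K$, relations (\ref{eq:small}), (\ref{eq:deep}) and (\ref{eq:full}) give
$$T(1_R+1_{\overline O})\prec(2n+1)(n+1)1_{Y\cup O}.$$
By the choice of $T$, we conclude that $1_R+1_{\overline O}\prec1_{Y\cup O}$.

{\em Assembling.} By thickening there are an open $V\supset R$ and a compact $Q\subset Y\cup O$ with $1_V+1_O\prec1_Q$. Apply Lemma~\ref{Lem:State}b to $L=Q\sm O\subset Y$:
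$$1_A\prec1_V+1_{B\sm L}\le(1_V+1_O)+1_{B\sm Q}.$$
Substitution gives $1_A\prec1_B$.
\end{Prf}

\subsection{Three Copies inside Two}

Call an invariant ring $\cR$ of relatively compact subsets of $\OM$ {\bf admissible} if, for every compact $K$ inside an open $V$, there is an open $D\in\cR$ with $K\subset D\subset\overline D\subset V$. For finite sums $\varphi,\psi$ of characteristic functions of members of $\cR$, define $\varphi\prec_\cR\psi$ in the same way as $\prec$, but with pieces in $\cR$.

\begin{Prop}\label{Prop:32}
If the action is amenable and $\cR$ is admissible, then $3\varphi\prec_\cR2\psi$ implies $\varphi\prec_\cR\psi$.
\end{Prop}

For clopen sets this is due to Glasner and Liu \cite[Theorem B]{GL} in the case of amenable groups, and to Liu, Ma and Wu \cite[Theorem B]{LMW} in the case of amenable groupoids; see also \cite{ET}. We give a direct proof in the present setting. It treats the statement as the sinkless orientation problem of \cite{Br}. Selecting edges by an order on a free group is suggested by \cite{Mi}, and the averaging over finite trees is in the spirit of \cite{Ad}.

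\begin{Prf}
Passing to $\OM\times C_N$, we may assume $\varphi=1_A$ and $\psi=1_B$. (The equivalence in Remark~\ref{Rmk:Amp} holds for $\prec_\cR$ by Boolean operations on the pieces.) After trimming, we have $D_p\in\cR$ and $x_p\in G$, for $p$ in a finite ordered set, with
$$\sum1_{D_p}=3\cdot1_A,\qquad\sum1_{x_pD_p}\le2\cdot1_B.$$
Call $p$ a {\bf port} at $\om$ if $\om\in D_p$. If $p<q$ are ports at $\om,\om'$ with $x_p\om=x_q\om'$, join them by an {\bf arc} from $\om$ to $\om'$ with label $\ell=(p,q)$. Thus $\om'=x_\ell\om$, where $x_\ell=x_q^{-1}x_p$. Each port belongs to at most one arc. We must select one port at each point of $A$, never both ports of an arc, so that the set where $p$ is selected belongs to $\cR$. Each rule below depends only on the membership of finitely many translates of $\om$ in finitely many sets of $\cR$, so this last requirement will hold.

Approximate the map in the definition of amenability on a finite partition of $A$ into members of $\cR$. This gives probability vectors $\rho_\om$, $\om\in A$, constant on the parts and supported in a finite set $F\subset G$, with
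\begin{equation}\label{eq:rho}
\|x_\ell\rho_\om-\rho_{\om'}\|_1<\tfrac23
\end{equation}
along every arc.

{\em Points on short circuits.} Let $\mathbb F$ be the free group on the labels, with a total order invariant under multiplication on both sides; such orders exist \cite{CR}. Put $x_{\ell^{-1}}=x_\ell^{-1}$. From a given point, a word $w=\ell_1\cdots\ell_n$ describes at most one path, an inverse letter meaning that an arc is traversed backwards. Call $w$ a {\bf circuit} at $\om$ if this path exists, $w$ is cyclically reduced, $1\le n\le\#F$, and $x_{\ell_n}\cdots x_{\ell_1}=e$. Let $A_1$ be the set of points having a circuit.

Inverting if necessary, each point of $A_1$ has a circuit $w<1$. For such $w$, let $u_0=1,u_1,u_2,\dots$ be the prefixes of $www\cdots$. They are distinct, and $u_{i+n}=wu_i<u_i$, so one of them, $u_j$, is largest. Define the {\bf height} of $w$ as $(u_j,j)\in\mathbb F\times\bZ^+$. Order heights lexicographically, and let $\mathbb F$ act by left multiplication on the first coordinate. This action preserves the order.

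Let $H(\om)$ be the least height of a circuit $w<1$ at $\om$. Take the first circuit $w$ attaining it, in a fixed list of words, and select the port through which its first letter $\ell$ leaves $\om$. The rotated word $\ell^{-1}w\ell<1$ is a circuit at $\om'=x_\ell\om$, with prefixes $\ell^{-1}u_{i+1}$. If $j\ge1$, the largest prefix is reached one step earlier. If $j=0$, it has been dropped. In both cases
$$\ell\cdot H(\om')<H(\om).$$
If the other port of this arc were selected too, we would also have $\ell^{-1}\cdot H(\om)<H(\om')$, which is impossible. Note that all arcs used so far have both ends in $A_1$.

{\em The other points.} Let $A_2=A\sm A_1$. If a point of $A_2$ has a port not belonging to an arc with both ends in $A_2$, select the first such port. This causes no conflict.

For $z\in\OM$ and $t>0$ form a multigraph $\Gamma(z,t)$. Its vertices are the $\gamma\in F$ with $\gamma z\in A_2$ and $\rho_{\gamma z}(\gamma)>t$. Vertices $\gamma$ and $x_\ell\gamma$ are joined by an edge labelled $\ell$ when an arc labelled $\ell$ starts at $\gamma z$. A cycle, including a loop or a double edge, would give a circuit at a point of $A_2$. So $\Gamma(z,t)$ is a forest. Root each tree at its first vertex in a fixed ordering of $F$.

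For a port $p$ at $\om\in A_2$, let $\eta(\om,p)$ be the sum over $\gamma\in F$ of the Lebesgue measure of the set of $t$ with the following property: $\gamma$ is a vertex of $\Gamma(\gamma^{-1}\om,t)$, and its edge towards the root leaves through $p$. Then
$$\sum_p\eta(\om,p)\le\sum_\gamma\rho_\om(\gamma)=1.$$
Every edge of a rooted forest points towards the root from exactly one of its ends. Hence, for an arc in $A_2$ from $\om$ to $\om'$ with label $\ell=(p,q)$, (\ref{eq:rho}) gives
$$\eta(\om,p)+\eta(\om',q)=\sum_\gamma\min\big(\rho_\om(\gamma),\rho_{\om'}(x_\ell\gamma)\big)>\tfrac23.$$
At each remaining point select the first of its three ports with $\eta\le\frac13$. The two ports of an arc are not both selected.
\end{Prf}

\subsection{Finite Dimension}

Assume (D). By Lemma~\ref{Lem:Dim} in the Appendix, $\OM$ is covered by invariant sets $Z_0,\dots,Z_d$ such that each ring
$$\cR_i=\{E\subset\OM:\ \overline E\text{ is compact and }\partial E\cap Z_i=\emptyset\}$$
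is admissible. For $E\in\cR_i$ we have $E\cap Z_i\subset E^\circ$.

\begin{Lem}\label{Lem:Str}
Suppose the action is amenable, $A$ is compact, $B$ is open, and $k1_A\prec M1_B$ with $k\ge3M^{8/5}$. Then for each $i$, the set $A\cap Z_i$ is covered by finitely many open sets having pairwise disjoint translates in $B$.
\end{Lem}

\begin{Prf}
Thicken the pieces to sets $D_p\in\cR_i$. Let $A'=\{\sum1_{D_p}\ge k\}\supset A$ and $B'=\bigcup x_pD_p\subset B$. For $j=\lceil\log_2M\rceil$ we have $3^j\le3M^{8/5}$, so $3^j1_{A'}\prec_{\cR_i}2^j1_{B'}$. Apply Proposition~\ref{Prop:32} $j$ times, and take the interiors of the resulting pieces.
\end{Prf}

The decompositions for different $i$ may collide. We prevent this by giving them disjoint parts of $B$.

\begin{Prop}\label{Prop:W}
An amenable action satisfying {\em (D)} satisfies {\em (W)}.
\end{Prop}

\begin{Prf}
Given $M$, put $J=(d+1)^2$. For an integer $m\ge M$ let
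$$k=2\cdot5^Jm,\qquad\Delta=(d+1)k,\qquad m_\nu=2\cdot5^{J-\nu}m\quad(1\le\nu\le J).$$
Fix $m$ so large that
\begin{equation}\label{eq:m}
km/2\ge3(M^2\Delta)^{8/5}.
\end{equation}
This is possible because the two sides grow like $m^2$ and $m^{8/5}$. We also have
\begin{equation}\label{eq:geom}
m_\nu\le k/2,\qquad\sum_{\mu>\nu}(m_\mu+M)\le m_\nu/2.
\end{equation}
By Remark~\ref{Rmk:Amp} it suffices to show that $k1_A\prec M1_B$ implies $1_A\prec1_B$.

{\em Bounding the overlaps.} By thickening and refinement, the pieces can be arranged as $k$ open covers of $A$, whose translates together cover each point of $B$ at most $M$ times. Each cover can be shrunk to one of order at most $d+1$. Indeed, for each $i$ shrink it to a disjoint cover of $A$ by members of $\cR_i$, take interiors, and unite over $i$ the sets coming from the same original set. We thus obtain compact $K_p$, open $V_p\supset K_p$, and $x_p\in G$ with
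\begin{equation}\label{eq:ports}
k1_A\le\sum1_{K_p},\qquad\sum1_{V_p}\le\Delta,\qquad\sum1_{x_pV_p}\le M1_B.
\end{equation}
Enumerate $\{0,\dots,d\}^2$ as $(i(\nu),j(\nu))$, $1\le\nu\le J$. Choose open sets $D_p^\nu\in\cR_{j(\nu)}$ with
$$K_p\subset D_p^1,\qquad\overline{D_p^\nu}\subset D_p^{\nu+1}\quad(\nu<J),\qquad\overline{D_p^J}\subset V_p.$$
For $T\subset\OM$ put
$$c_\nu(\om,T)=\#\{p:\ \om\in D_p^\nu,\ x_p\om\in T\}.$$
This count is non-decreasing in $\nu$ and in $T$.

{\em A sparse selection for each $\nu$.} The {\bf type} of a point $\zeta\in\bigcup_px_pD_p^\nu$ is the set of $p$ with $\zeta\in x_pD_p^\nu$. It has at most $M$ elements. Call the corresponding points $x_p^{-1}\zeta$ the {\bf neighbours} of $\zeta$.

Start with $T=\emptyset$ and go through the types in turn. At each turn add to $T$ all points of that type whose neighbours all have $c_\nu(\cdot,T)<m_\nu$. In one turn a count rises by at most $M$, and only if it was below $m_\nu$. The final set $T_\nu\subset B$ belongs to $\cR_{j(\nu)}$, and
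\begin{equation}\label{eq:touch}
c_\nu(\om,T_\nu)\le m_\nu+M\qquad\text{for all }\om\in\OM.
\end{equation}
Moreover, each point of $\bigcup_px_pD_p^\nu$ outside $T_\nu$ has a neighbour with $c_\nu(\cdot,T_\nu)\ge m_\nu$.

Define open sets
$$S_\nu=\{\om:c_\nu(\om,T_\nu^\circ)\ge m_\nu\},\qquad
O_{pq}^\nu=D_p^\nu\cap x_p^{-1}x_q(D_q^\nu\cap S_\nu),$$
and let $N_\nu$ be the open set of points lying in at least $k/2$ of the $O_{pq}^\nu$. By (\ref{eq:ports}),
\begin{equation}\label{eq:two}
\sum_{p,q}1_{x_q^{-1}x_pO_{pq}^\nu}\le M\Delta\,1_{S_\nu}.
\end{equation}

We claim that $A\cap Z_{j(\nu)}\subset N_\nu$. On the invariant set $Z_{j(\nu)}$ the counts for $T_\nu$ and $T_\nu^\circ$ agree. Let $\om\in A\cap Z_{j(\nu)}$. If $\om\in S_\nu$, then $\om\in O_{pp}^\nu$ for at least $k$ indices $p$. Otherwise there are at least $k-m_\nu\ge k/2$ indices $p$ with $\om\in D_p^\nu$ and $x_p\om\notin T_\nu$. For each of them $x_p\om$ has a neighbour in $S_\nu$, so $\om\in O_{pq}^\nu$ for some $q$. This proves the claim.

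{\em Making the selections disjoint.} For each $i$, the $N_\nu$ with $i(\nu)=i$ cover $A$. Choose compact $A_\nu\subset N_\nu$ with the same property. By (\ref{eq:two}) and splitting, there are compact $S_\nu'\subset S_\nu$ with
$$(k/2)1_{A_\nu}\prec M\Delta\,1_{S_\nu'}.$$
By compactness there are open sets $P_\nu$, with compact closure in $T_\nu^\circ$, such that $c_\nu(\cdot,P_\nu)\ge m_\nu$ on $S_\nu'$. The open sets
$$B_\nu=P_\nu\sm\bigcup_{\mu>\nu}\overline{P_\mu}$$
are pairwise disjoint. For $\mu>\nu$, (\ref{eq:touch}) gives
$$c_\nu(\om,\overline{P_\mu})\le c_\mu(\om,T_\mu)\le m_\mu+M.$$
So by (\ref{eq:geom}), $c_\nu(\cdot,B_\nu)\ge m_\nu/2\ge m$ on $S_\nu'$. With (\ref{eq:ports}) this yields $m1_{S_\nu'}\prec M1_{B_\nu}$, and hence
$$(km/2)1_{A_\nu}\prec M^2\Delta\,1_{B_\nu}.$$

Let $B^{(i)}$ be the union of the $B_\nu$ with $i(\nu)=i$. Adding the relations, we get
$$(km/2)1_A\prec M^2\Delta\,1_{B^{(i)}}\qquad(i=0,\dots,d).$$
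By (\ref{eq:m}) and Lemma~\ref{Lem:Str}, $A\cap Z_i$ is covered by finitely many open sets with disjoint translates in $B^{(i)}$. The $Z_i$ cover $\OM$ and the $B^{(i)}$ are disjoint subsets of $B$. Therefore $1_A\prec1_B$.
\end{Prf}

\subsection{Conclusion of the Proofs}

Theorem~\ref{Thm:Main} follows from Proposition~\ref{Prop:W} and Theorem~\ref{Thm:Red}.

\begin{Prf}[Proof of Theorem~\ref{Thm:Eq}]
We use the back-and-forth scheme of \cite[\S3.4]{Le}. Call a continuous upper function {\em simple}. Both $f$ and $g$ are suprema of increasing sequences of simple functions.

Suppose simple $f_0\le f$ and $g_0\le g$ have been equidecomposed by finitely many compact open sets, and let $\varphi\le f-f_0$ be simple. By softness, $\{g>g_0\}$ and $\{f>f_0+\varphi\}$ both have saturation $U$. So for every non-zero invariant Radon measure $\lambda$ on $U$,
$$\int(g-g_0)\,d\lambda=\int(f-f_0)\,d\lambda>\int\varphi\,d\lambda.$$
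Theorem~\ref{Thm:Main} gives $\varphi\prec g-g_0$. Thicken the pieces to compact open sets and trim them so that their sum is $\varphi$. This extends the equidecomposition to $f_0+\varphi$.

The same argument applies with $f$ and $g$ exchanged. Alternate the two, at the $n$-th round absorbing the $n$-th terms of both increasing sequences.
\end{Prf}

\section{Some Applications}\label{S:AP}

\subsection{Dynamical Comparison}

\begin{Cor}
Let a countable group $G$ act on a finite-dimensional compact metrizable space. Suppose that $G$ is amenable, or that the action is minimal and amenable. Let $A$ be closed and $B$ non-empty open, with $\mu(A)<\mu(B)$ for every invariant probability measure $\mu$. Then $A$ is covered by finitely many open sets having pairwise disjoint translates in $B$.
\end{Cor}

\begin{Prf}
We have $\spn B=\OM$. This is clear for a minimal action. If $G$ is amenable, a non-empty complement of $\spn B$ would carry an invariant probability measure with $\mu(B)=0$. Apply Theorem~\ref{Thm:Main}(ii) and thicken the pieces.
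\end{Prf}

\subsection{Boolean Algebras}

\begin{Cor}
Let an amenable group act on a Boolean algebra, let $E,F$ be elements with $E$ covered by finitely many translates of $F$, and let $p,q\ge1$. Suppose that $\mu(E)<q/p$ for every invariant finitely additive $[0,\infty]$-valued measure with $\mu(F)=1$. Then $p$ copies of $E$ can be cut into finitely many elements of the algebra whose translates fit disjointly into $q$ copies of $F$.
\end{Cor}

\begin{Prf}
Work in the Stone space. A non-zero invariant Radon measure on $\spn F$ gives $F$ finite positive mass. It defines a finitely additive measure on the algebra, with value $\infty$ on elements not contained in $\spn F$. Apply Theorem~\ref{Thm:Main}(ii) to $p1_E$ and $q1_F$, and take the pieces clopen.
\end{Prf}

The case $F=1$ is Levy's question, and for countable groups it follows from \cite{GL}. Here $F$ is arbitrary. For instance, the corollary applies to any two Borel sets satisfying its hypotheses in a Borel action of an amenable group, and gives Borel pieces with no exceptional null set.

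\subsection{Ample Groupoids}

\begin{Cor}
Let $\mathcal G$ be a locally compact Hausdorff, topologically amenable, ample \'etale groupoid with compact unit space. Then its clopen type semigroup is almost unperforated: $(n+1)\alpha\le n\beta$ implies $\alpha\le\beta$.
\end{Cor}

\begin{Prf}
By \cite[Theorem B]{LMW}, $3\alpha\le2\beta$ implies $\alpha\le\beta$ in this semigroup. Let $\OM$ be two copies of the unit space. Each compact open bisection defines an involution of $\OM$, exchanging its source in the first copy with its range in the second. Let $G$ be the group these involutions generate. Its action has the same clopen type semigroup as $\mathcal G$, and on continuous upper functions $\prec$ is the order of that semigroup.

Suppose $3^ja\prec2^jb$, with pieces $K_i$ thickened to be clopen. Put
$$\varphi=\Big\lfloor3^{-j}\sum1_{K_i}\Big\rfloor\ge a,\qquad
\psi=\Big\lceil2^{-j}\sum1_{x_iK_i}\Big\rceil\le b.$$
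Then $3^j\varphi\prec2^j\psi$, so $\varphi\prec\psi$ by the quoted theorem. Thus (W) holds, and Theorem~\ref{Thm:Red} applies.
\end{Prf}

\appendix
\section{Appendix}
\subsection{Invariant Zero-Dimensional Decompositions}

We use three classical facts about separable metric spaces \cite[1.5.3, 1.2.11, 1.7.7]{En}. A countable union of closed sets of dimension at most $r$ has dimension at most $r$. Two disjoint closed sets can be separated by a closed set missing any given zero-dimensional subspace. Covering dimension equals inductive dimension.

\begin{Lem}\label{Lem:Dim}
Under {\em (D)}, $\OM$ is a finite union of invariant sets $Z_i$ such that, for each $i$, the relatively compact sets whose boundary misses $Z_i$ form an admissible ring.
\end{Lem}

\begin{Prf}
If $\OM$ is totally disconnected, take $Z_0=\OM$ and use compact open sets.

Otherwise, let $Y$ be an invariant subspace of dimension at most $r$. Choose a countable base of $Y$ whose relative boundaries have dimension at most $r-1$. The union $Y'$ of all translates of these boundaries is invariant and, $G$ being countable, has dimension at most $r-1$. The invariant set $Y\sm Y'$ has a base of clopen sets. Starting from $Y=\OM$ and repeating with $Y'$, we cover $\OM$ by finitely many invariant sets of dimension at most zero. The separation theorem and local compactness give admissibility.
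\end{Prf}

\end{document}
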